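\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\xR{\mathbb{R}}
\def\eps{\varepsilon}
\def\sT{\mathsf{T}}
\def\sM{\mathsf{M}}
\def\sd{\mathsf{d}}
\def\se{\mathsf{e}}
\def\sw{\mathsf{w}}
\def\sr{\mathsf{r}}
\def\J{\mathcal{J}}
\def\R{\mathcal{R}}
\def\F{\mathcal{F}}
\def\T{\mathcal{T}}
\def\B{\mathbf{B}}
\def\n{\mathbf{n}}
\def\fh{\mathfrak{h}}

\title[Finite Time Breakup of a Capillary Water Jet]{Finite Time Breakup of a Capillary Water Jet from Arbitrarily Small Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A thin column of water, once disturbed, breaks into pieces. The theory of Plateau and Rayleigh explains why the disturbance grows, but not whether the equations of motion actually sever the column. In this paper, we prove that they can. The jet is infinitely long and axisymmetric, and obeys the irrotational free-boundary Euler system with surface tension. In every Sobolev space we find arbitrarily small deformations of the cylinder such that the liquid, released from rest, pinches off in finite time: the radius tends to zero at exactly one point and the velocity blows up. The neck is asymptotically self-similar with radius of order $(T_*-t)^\alpha$, and every exponent $2/3<\alpha<2$ occurs. This solves, for the infinite jet, the problem of constructing neck-pinch singularities raised by Shao-Yang. The main step is a solvability theory for the linearized system, which is elliptic in space-time for long waves and dispersive for short waves, with bounds that are polynomial in the slenderness of the neck.
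\end{abstract}
\maketitle

\section{Introduction}

\subsection{The Capillary Jet System}
Let an ideal liquid occupy the region $\{r<1+\eta(t,x)\}$, where $x\in\xR$ is the axial coordinate and $r$ is the distance to the axis. The flow is incompressible, irrotational and axisymmetric, and there is no gravity. We choose units in which the density, the surface tension coefficient and the radius at infinity equal $1$. Let $\Psi$ be the harmonic velocity potential, $\psi$ its boundary trace, and $G[\eta]\psi=(\Psi_r-\eta_x\Psi_x)|_{r=1+\eta}$. The motion is governed by
\begin{equation}\label{EQ}
\left\{\begin{aligned}
&\partial_t\eta=G[\eta]\psi,\\
&\partial_t\psi+\frac12\psi_x^2-\frac{(\psi_x\eta_x+G[\eta]\psi)^2}{2(1+\eta_x^2)}
=\frac{\eta_{xx}}{(1+\eta_x^2)^{3/2}}-\frac1{(1+\eta)\sqrt{1+\eta_x^2}}+1.
\end{aligned}\right.
\end{equation}
This system is locally well-posed in Sobolev spaces when the radius $1+\eta$ is positive \cite{HK,Yang}. We ask whether the radius can reach zero.

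\subsection{Observed Breakup and Formal Theories}
Linearizing \eqref{EQ} at the cylinder gives
$$
\partial_t^2\hat\eta(\zeta)=\zeta\frac{I_1(\zeta)}{I_0(\zeta)}(1-\zeta^2)\hat\eta(\zeta),
$$
where $I_0,I_1$ are modified Bessel functions. Frequencies $0<|\zeta|<1$ grow and frequencies $|\zeta|>1$ oscillate. This is the Rayleigh-Plateau instability \cite{Ray}. In experiments the growth ends with the rupture of the jet; see the review \cite{EV}.

There are two formal descriptions of inviscid rupture. In the first, all lengths scale like $(T_*-t)^{2/3}$ \cite{KM}. The corresponding profile was computed by Day-Hinch-Lister \cite{DHL}, and it overturns. In the second, the neck stays slender and obeys a one-dimensional long wave system; see Ting-Keller \cite{TK} and Fontelos-Vel\'azquez \cite{FV} for its similarity solutions and breakup mechanisms. The long wave system is elliptic, so its Cauchy problem is ill-posed. Computations with one-dimensional models suggest that slenderness is typically lost before rupture \cite{Pap,Egg}. It has therefore been unclear whether slender breakup describes any solution of the Euler equations.

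\subsection{The Main Result}

\begin{theorem}\label{Main}
Fix $\alpha\in(2/3,2)$ and an integer $k\ge6$, and put $\beta=1-\alpha/2$. For every sufficiently large $T_*$, the system \eqref{EQ} has a solution
$$
(\eta,\psi)\in C^0\big((-T_*,T_*);H^k(\xR)\times H^k(\xR)\big)
$$
with the following properties, where $\eps=T_*^{-1/2}$ and $\tau=\eps(T_*-|t|)$.
\begin{itemize}
\item The liquid starts from rest, close to the cylinder: $\psi(0)=0$ and $\|\eta(0)\|_{H^k}\le T_*^{-k}$.
\item The jet pinches off at the single point $x=0$ as $|t|\to T_*$. With constants independent of $t,x,T_*$,
\begin{equation}\label{Shape}
1+\eta(t,x)\simeq\min\big\{1,\ \tau^\alpha+|\eps x|^{\alpha/\beta}\big\},\qquad|\eta_x(t,x)|\lesssim\eps .
\end{equation}
The surface converges locally uniformly, and the limiting liquid region consists of two components, each ending in a cusp.
\item The neck is asymptotically self-similar. There is a smooth positive even function $\mathsf H$, depending only on $\alpha$, such that as $\tau\to0$,
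$$
\tau^{-\alpha}\big(1+\eta(t,\tau^\beta X/\eps)\big)\to\mathsf H(X)\quad\text{locally uniformly in }X,
\qquad\|\psi_x(t)\|_{L^\infty}\simeq\tau^{-\alpha/2}.
$$
\end{itemize}
\end{theorem}

Thus the Rayleigh-Plateau instability can carry an arbitrarily small disturbance all the way to a change of topology. The mechanism is capillary throughout. No kinetic energy is supplied initially, and surface tension balances inertia at leading order up to the singular time. The theorem also shows that the equations do not select a single pinching rate.

\begin{remark}
Shao-Yang \cite[Section 1.6]{SY} pose the construction of neck-pinch singularities for \eqref{EQ} as an open problem. They also conjecture a trichotomy for the dynamics near the infinite cylinder, whose third alternative is singularity formation in both time directions. Theorem \ref{Main} shows that this alternative occurs in every neighborhood of the cylinder. It does not prove the full trichotomy. The index $k$ is arbitrary but finite, and we make no claim of stability.
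\end{remark}

\subsection{Earlier Work and Limitations of Known Methods}
Shao-Yang \cite{SY} constructed local stable and unstable manifolds for \eqref{EQ}; see also Shatah-Zeng \cite{SZ}. These describe the departure from the cylinder while the perturbation is small.

Several other singularities are known for free surfaces with surface tension. In a splash \cite{CCFGG,CS}, two parts of a smooth surface collide across the air. Luo-Yang \cite{LY} construct a tubular cavity that collapses onto a circle, by an inertial mechanism for which surface tension is of lower order. Carballeira, Castro-L\'opez, Garc\'ia-Ju\'arez, G\'omez-Serrano and Pasquariello \cite{CCGGP} construct self-similar planar capillary waves that form a corner of angle close to $\pi$. None of these solutions severs a liquid neck. We are not aware of a published construction of a finite time singularity for \eqref{EQ}.

A standard way to obtain a continuum of blow-up rates, as in \cite{KST}, is to build a very accurate approximate solution and correct it by solving backward from the singular time. This fails here. A neck of radius $\tau^\alpha$ is itself unstable, with growth rate $\tau^{-3\alpha/2}$ in both time directions. The linearized flow therefore amplifies errors by $\exp(c\eps^{-1}\tau^{1-3\alpha/2})$, which exceeds every power of $\tau^{-1}$. In addition, short capillary waves travel at unbounded speed and can enter the neck from far away.

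\subsection{Idea of the Proof}
We never solve a Cauchy problem for the correction. We find it on the whole space-time region at once, and the initial shape is an output of the construction.

\subsubsection{A Long Wave Orbit from the Cylinder to Pinch-off}
The hodograph transformation linearizes the long wave system; see Trubnikov-Zhdanov \cite{TZ} for its use in systems of this kind. In Section \ref{Sec2} we use it to connect the cylinder at $t=-\infty$ to a self-similar pinch-off. For $\alpha>2/3$ the neck becomes more slender as it shrinks, so this orbit extends to an approximate solution of \eqref{EQ} of arbitrarily high order.

\subsubsection{One Multiplier for Both Regimes}
For the linearization at the cylinder,
$$
-\frac{d}{dt}\int x\,\eta_x\psi\,dx=\frac12\int\Big(\eta^2+\eta_x^2+\int_0^1(3\Psi_x^2+\Psi_r^2)\,r\,dr\Big)dx .
$$
The right-hand side is positive on growing and oscillating frequencies alike. Momentum multipliers of this kind underlie the Morawetz inequalities of Alazard-Ifrim-Tataru \cite{AIT}, and their use together with duality for equations of mixed type goes back to Morawetz and Friedrichs \cite{Mor,Fri}. In Section \ref{Sec4} we replace $x$ by a weight vanishing to high order at the pinch point. Duality then gives solutions of the linearized system that vanish to high order there.

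\subsubsection{The Nonlinear Problem}
We keep the potential inside the liquid as an unknown, as in Luke's variational principle \cite{Luke}, so that all operators are local (Section \ref{Sec3}). The linear solution loses one derivative relative to an elliptic problem. We recover it by differentiating the equation and including the top order nonlinear term in the linear operator. The linear solution is not unique, so Section \ref{Sec5} concludes with a set-valued fixed point theorem.

\subsection{Future Perspectives}
Our multiplier uses the escape of short waves to spatial infinity, so the periodic jet needs a further idea. We expect the solutions of Theorem \ref{Main} to be highly unstable, and generic breakup to follow the overturning profile of \cite{DHL}. That case, $\alpha=2/3$, is outside the reach of a long wave expansion.

\section{Pinch-off in the Long Wave Regime}\label{Sec2}

\subsection{Scaling}
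Let $\eps=T_*^{-1/2}$. From now on $t,x,\Psi$ stand for $\eps(t-T_*),\eps x,\eps\Psi$, so the time interval $[0,T_*)$ becomes $I=[-1/\eps,0)$. We write $R=1+\eta$, and $\partial^E_t$ for the time derivative at fixed $x$. The system \eqref{EQ} says that the following quantities vanish, the first for $r<R$ and the others at $r=R$:
\begin{equation}\label{Res}
\begin{aligned}
\R_0&=\Psi_{xx}+\eps^{-2}(\Psi_{rr}+r^{-1}\Psi_r),\qquad
\R_1=\partial_t^ER+\Psi_xR_x-\eps^{-2}\Psi_r,\\
\R_2&=\partial^E_t\Psi+\frac12\Psi_x^2+\frac{\Psi_r^2}{2\eps^2}+\frac1{R\sqrt{1+\eps^2R_x^2}}-\frac{\eps^2R_{xx}}{(1+\eps^2R_x^2)^{3/2}}-1 .
\end{aligned}
\end{equation}
As $\eps\to0$, formally $R\to h(t,x)$ and $\Psi\to f(t,x)$, where
\begin{equation}\label{LW}
\partial_t^Eh+uh_x+\tfrac12hu_x=0,\qquad\partial_t^Ef+\tfrac12u^2+h^{-1}-1=0,\qquad u=f_x .
\end{equation}
Define the mass coordinate by $dm=h^2(dx-u\,dt)$. The symbol $\partial_t$ will always denote the derivative at fixed $m$. Then $\partial_x=h^2\partial_m$, $\partial_t^E=\partial_t-u\partial_x$, and \eqref{LW} becomes
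\begin{equation}\label{LWm}
\partial_t(h^{-2})=\partial_mu,\qquad\partial_tu=\partial_mh .
\end{equation}

\subsection{The Connecting Orbit}
Put $\gamma=1+3\alpha/2\in(2,4)$ and
$$
\Sigma=\{\xi=\sigma+i\vartheta:|\vartheta|\le\pi/2\},\qquad\Pi=\{(t,m):t\le0\}\setminus\{(0,0)\}.
$$
A \emph{weight} is a positive function $\sw$ on $\Sigma$ with $\nabla\log\sw\in C_b^\infty(\Sigma)$. We set $S(\sw)=\sw\,C_b^\infty(\Sigma)$.

\begin{proposition}\label{Orbit}
There are a diffeomorphism $(t,m):\Sigma\to\Pi$, weights $\sT,h$, and a function $u$ such that $(h,u)$ solves \eqref{LWm}, with $h$ even and $u$ odd in $m$. Writing $\sM=h^{3/2}\sT$ and $\sd=(1+\sT)^{-1}$, we have:
\begin{enumerate}[label=\textbf{(S\arabic*)}]
\item\label{S1} $\sT\simeq|t|+|m|+|m|^{1/\gamma}$ and $h\simeq\min(1,\sT^\alpha)$. Hence $\sM\simeq|m|+\sM(t,0)$ for $t<0$.
\item\label{S2} $\sT\partial_t\xi=\mathsf g$ and $\sM\partial_m\xi=i\sqrt2\,\mathsf g$, where $\mathsf g,1/\mathsf g\in S(1)$.
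\item\label{S3} The functions $h-1$, $\nabla\log h$ and $h^{1/2}u$ belong to $S(\sd^n)$ for every $n$.
\item\label{S4} As $t\uparrow0$, the functions $|t|^{-\alpha}h(t,|t|^\gamma\,\cdot)$ and $|t|^{\alpha/2}u(t,|t|^\gamma\,\cdot)$ converge locally uniformly to smooth functions $h_*>0$ and $u_*\not\equiv0$.
\end{enumerate}
\end{proposition}

The weights $\sT$ and $\sM$ are the local scales of time and mass.

\begin{proof}
\textbf{Step 1: Hodograph Transformation.}
Let $Z$ be holomorphic on $\Sigma$ with $\sr=\operatorname{Re}Z>0$, and let $t$ solve $\operatorname{div}(\sr^{-3}\nabla t)=0$. This equation is the integrability condition for defining $m$ by
\begin{equation}\label{Hodo}
dt+i\sqrt2\,\sr^3dm=W\,d\xi,\qquad W=t_\sigma-it_\vartheta .
\end{equation}
If $(t,m)$ is a diffeomorphism, then $\partial_t\xi=1/W$ and $\partial_m\xi=i\sqrt2\,\sr^3/W$. Hence $\partial_mZ=i\sqrt2\,\sr^3\partial_tZ$, which is \eqref{LWm} for
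$$
h=\sr^{-2},\qquad u=2\sqrt2\operatorname{Im}Z .
$$

\noindent\textbf{Step 2: Choice of $Z$.}
For $0<c<1$ let $Q_\infty=\frac{15}4c^2\sec^2(c\vartheta)$. Let $\mu_c^2$ be the first Dirichlet eigenvalue of $-\partial_\vartheta^2+Q_\infty$ on $(-\pi/2,\pi/2)$, with eigenfunction $\Theta>0$. Then $(\mu_c/c)^2$ is the first eigenvalue of $-\partial^2+\frac{15}4\sec^2$ on $(-c\pi/2,c\pi/2)$. It is continuous in $c$ and tends to $\infty$ as $c\to0$. As $c\to1$ it tends to $25/4$, the eigenvalue of $\cos^{5/2}$. Since $\nu:=2/\alpha>1$, we can fix $c$ with $\mu_c/c=\nu+3/2$. Set
$$
Z=1+c_0\exp\big(c\xi-e^{-\xi/2}\big).
$$
The second term has positive real part for large $\sigma$, so $\sr\ge1/2$ on $\Sigma$ if $c_0>0$ is small. As $\sigma\to-\infty$, $Z-1$ decays faster than any exponential. As $\sigma\to+\infty$, $Z=c_0e^{c\xi}(1+O(e^{-2\delta\sigma}))$ for some $\delta>0$. Here and in Step 3, asymptotic formulas hold with all derivatives.

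\noindent\textbf{Step 3: Construction of $t$ and $m$.}
For $t=-\sr^{3/2}F$ the equation reads
$$
(-\Delta+Q)F=0,\qquad Q=\tfrac{15}4|\nabla\log\sr|^2\ge0 .
$$
The potential $Q$ decays faster than any exponential at $-\infty$, and $Q=Q_\infty+O(e^{-2\delta\sigma})$ at $+\infty$. So $Qe^{-\sigma}\cos\vartheta\in H^\infty(\Sigma)$, and the Lax-Milgram theorem gives a solution $F=e^{-\sigma}\cos\vartheta+\tilde F$, even in $\vartheta$, with $\tilde F\in H_0^1\cap H^\infty$. By the maximum principle and Hopf's lemma, $F>0$ in the interior and $F_\vartheta\ne0$ on $\partial\Sigma$.

For large $\sigma$, the functions $e^{-\mu_c\sigma}(1\mp e^{-\delta\sigma})\Theta$ are a supersolution and a subsolution. Hence $F\simeq e^{-\mu_c\sigma}\Theta$, and $(-\Delta+Q_\infty)F=O(e^{-(\mu_c+2\delta)\sigma})$. Expanding in eigenfunctions in $\vartheta$ and using elliptic estimates gives $F=e^{-\mu_c\sigma}(c_1\Theta+o(1))$, where $c_1>0$ by the lower bound. Normalize $m=0$ on $\vartheta=0$ and integrate $m_\vartheta=t_\sigma/(\sqrt2\,\sr^3)$. Since $\gamma\nu=\nu+3$,
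\begin{equation}\label{Ends}
\begin{aligned}
t&=-e^{-\sigma}(\cos\vartheta+o(1)),&m&=2^{-1/2}e^{-\sigma}(\sin\vartheta+o(1)),&\sigma&\to-\infty,\\
t&=-e^{-\nu c\sigma}(\Theta_1(\vartheta)+o(1)),&m&=e^{-\gamma\nu c\sigma}(\Theta_2(\vartheta)+o(1)),&\sigma&\to+\infty.
\end{aligned}
\end{equation}
Here $\Theta_1$ is positive in the interior with simple zeros at $\pm\pi/2$, and $\Theta_2$ is odd and strictly increasing.

\noindent\textbf{Step 4: Invertibility.}
On $\partial\Sigma$, $W$ is purely imaginary and nonzero. For large $|\sigma|$ it is a positive multiple of $e^{-i\vartheta}+o(1)$ or of $\nu c\Theta_1+i\Theta_1'+o(1)$. So $W$ avoids $(-\infty,0]$ on the boundary of a long rectangle, and has winding number zero there. The equation for $t$ gives $|\bar\partial W|\le C|W|$. By the similarity principle \cite[Chapter III]{Vek}, $W$ is locally a holomorphic function times a continuous nonvanishing one. Its zeros would have positive index, so there are none.

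Thus $(t,m)$ is a local diffeomorphism. We have $t<0$ in the interior, and by \eqref{Ends} the two boundary lines are mapped monotonically onto the half-lines $\{t=0,\pm m>0\}$. The map $\Sigma\to\Pi$ is proper by \eqref{Ends}. It is therefore a covering of a simply connected space, hence a diffeomorphism.

Take $\sT=e^{-\sigma}(1+e^\sigma)^{1-\nu c}$ and $\mathsf g=\sT/W$. Then \ref{S1}--\ref{S3} follow from \eqref{Ends} and the formula for $Z$. Finally, $m/|t|^\gamma\to\Theta_2/\Theta_1^\gamma$ as $\sigma\to+\infty$. This is a diffeomorphism from $(-\pi/2,\pi/2)$ onto $\xR$, because $\Theta_1\Theta_2'-\gamma\Theta_2\Theta_1'$ is a multiple of the limit of the normalized Jacobian of $(t,m)$, which is nonzero by \ref{S2}. Together with the asymptotics of $Z$, this gives \ref{S4}.
\end{proof}

We return to the axial variable by $x=\int_0^mh^{-2}dm'$, which satisfies $\partial_tx=u$. Since $\gamma-2\alpha=\beta>0$, \ref{S1} gives $|x|\simeq|m|h^{-2}$, and therefore
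\begin{equation}\label{hx}
h\simeq\min\{1,\ |t|^\alpha+|x|^{\alpha/\beta}\}.
\end{equation}
We define $f$ by $df=uh^{-2}dm+(\frac12u^2-h^{-1}+1)dt$, with $f\to0$ as $\sT\to\infty$. Then \eqref{LW} holds, and $f$ decays faster than any power of $\sT^{-1}$.

\subsection{Approximate Solutions of Any Order}
Define the \emph{local slenderness} and the derivative at the scale of the radius by
$$
\se=\eps h^{3/2}/\sT\simeq\eps\min(\sT^{3\alpha/2-1},\sT^{-1}),\qquad D=\eps h\partial_x=\eps h^3\partial_m=\se\,\sM\partial_m .
$$
Because $\alpha>2/3$, there is $C_\alpha$ such that
\begin{equation}\label{Poly}
\se\lesssim\eps\,\sd,\qquad\eps^{-1}+h^{-1}+\sT+\sT^{-1}\lesssim\se^{-C_\alpha}.
\end{equation}
From now on, $F=O(\sw)$ means that $|(\sM\partial_m)^jF|\le C_j\sw$ on $I\times\xR$ for all $j$, uniformly in $\eps$.

\begin{proposition}\label{Approx}
For every $K\ge2$ and small $\eps$, there are smooth $R_a,\Psi_a$, with $\Psi_a=0$ at $t=-1/\eps$, whose residuals \eqref{Res} satisfy
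$$
\sT\R_0,\ \ \sT h^{-1}\R_1,\ \ h\R_2=O(\se^{2K}).
$$
With $\Phi_a(t,x,\varrho)=\Psi_a(t,x,\varrho R_a)$, $0\le\varrho\le1$, we have
$$
R_a/h-1=O(\se^2\sd),\qquad\Phi_a-f,\ \ \partial_\varrho\Phi_a=O(\sT h^{-1}\se^2\sd).
$$
Where $\sT\ge1$, also $R_a-1=O(\sd^K)$ and $\Phi_a=O(\sd^K)$.
\end{proposition}

\begin{proof}
Put $n=4K+1$ and $\sw_j=(\se/\eps)^{2j}\sd^n$. We look for
$$
R_a=h\Big(1+\sum_{j=1}^{K-1}\eps^{2j}q_j\Big),\qquad
\Psi_a=\sum_{l=0}^K\frac{(-\eps^2r^2/4)^l}{(l!)^2}\partial_x^{2l}\Big(f+\sum_{j=1}^{K-1}\eps^{2j}f_j\Big),
$$
with $q_j\in S(\sw_j)$ and $f_j\in S(\sT h^{-1}\sw_j)$. By \ref{S2} and \ref{S3}, the operators $\sT\partial_t^E$ and $\sT h^{-1/2}\partial_x$ preserve each class $S(\sw)$. The expression $\R_0$ telescopes to the second $x$-derivative of the term $l=K$, which has the stated size.

The expressions $\sT h^{-1}\R_1$ and $h\R_2$ are smooth functions of $\se^2$ and of finitely many elements of $S(1)$. Their terms of order zero in $\eps$ vanish by \eqref{LW}. The terms of order $\eps^{2j}$ vanish if
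$$
\partial_tq_j+\tfrac12\partial_m(h^4\partial_mf_j)=k_j,\qquad\partial_tf_j-h^{-1}q_j=k'_j,
$$
where $k_j\in S(\sT^{-1}\sw_j)$ and $k'_j\in S(h^{-1}\sw_j)$ are determined by lower orders. They carry the factor $\sd^n$ because each of their terms contains $u$, $h_x$, an earlier corrector, or a derivative of one of these. Eliminating $q_j$ gives
$$
\partial_t(h\partial_tf_j)+\tfrac12\partial_m(h^4\partial_mf_j)=k_j+\partial_t(hk_j')\in S(\sT^{-1}\sw_j).
$$
By \ref{S2}, the operator on the left is $h\sT^{-2}|\mathsf g|^2$ times the Laplacian on $\Sigma$ with first order terms in $C_b^\infty$. Lemma \ref{Strip} yields $f_j$, and then $q_j$, in the required classes. Taylor's formula bounds the remainders.

Finally, multiply $\Psi_a$ by $\chi(\eps t)$, where $\chi(-1)=0$ and $\chi=1$ on $[-1/2,0]$. Where $\chi\ne1$ we have $\sd\lesssim\eps$, so $\sd^2\lesssim\se$. The cut-off changes the normalized residuals by $O(\sd^{n-1})=O(\se^{2K})$ and preserves the other bounds.
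\end{proof}

\section{The Equation for the Correction}\label{Sec3}

The construction has large integer parameters $s,N,K$, chosen in this order, and $\eps$ is chosen last. Only finitely many derivatives are used. In Sections \ref{Sec3} and \ref{Sec4}, $C$ denotes a constant independent of $N,K,\eps$. This may rely on the smallness of $\eps$: a bound $C+C_{N,K}\eps^{1/2}$ is written as $C$.

\subsection{A Local Variational Form}
Let $\fh=L^2((0,1),\varrho\,d\varrho)$ and $\fh^1=\{\phi\in\fh:\phi_\varrho\in\fh\}$. For $\phi\in\fh^1$ we write
$$
\varphi=\phi(1)=\bar\phi+\phi^\circ,\qquad\bar\phi=2\int_0^1\phi\,\varrho\,d\varrho,\qquad\phi^\circ=\int_0^1\varrho^2\phi_\varrho\,d\varrho .
$$
Set $\kappa=\eps^{-1}h^{-1/2}$, so that $\se\kappa=h/\sT$ and $\kappa D=h^{5/2}\partial_m$. We use the unknowns $A=R^2/2$ and $\Phi(t,x,\varrho)=\Psi(t,x,\varrho R)$. The sum of the kinetic and surface energy densities is
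$$
\frac12\int_0^R(\Psi_x^2+\eps^{-2}\Psi_r^2)\,r\,dr+R\sqrt{1+\eps^2R_x^2}=hE(P),
$$
where $P=P(A,\Phi)=(h^{-2}A,\,h^{-2}DA,\,\kappa D\Phi,\,\kappa\Phi_\varrho)\in\xR^2\times\fh^2$ and
$$
E(P)=P_1\Big\|P_3-\frac{P_2}{2P_1}\varrho P_4\Big\|_\fh^2+\frac12\|P_4\|_\fh^2+\sqrt{2P_1+P_2^2}.
$$
For a compactly supported variation $(A',\Phi')$, put $\Psi'=\Phi'-\frac{A'}{2A}\varrho\Phi_\varrho$. Green's formula gives
\begin{multline}\label{Luke}
\iint\Big(\Phi'|_{\varrho=1}\partial_t^EA-A'\partial_t^E\Phi|_{\varrho=1}-h\nabla E(P)\cdot P(A',\Phi')+A'\Big)dx\,dt\\
=\iint\Big(\int_0^R\R_0\Psi'r\,dr+R\,\R_1\Psi'|_{r=R}-\R_2A'\Big)dx\,dt .
\end{multline}
We substitute $(A,\Phi)=(R_a^2/2+h^2q,\ \Phi_a+\phi)$ and $(A',\Phi')=(h^2q',\phi')$. With $w=(q,\phi)$ and $v'=(q',\phi')$, the left-hand side is denoted by $\langle\F(w),v'\rangle$. We must solve $\F(w)=0$.

Let $\mathcal D$ be the space of smooth compactly supported maps $v=(q,\phi):I\times\xR\to\xR\times\fh^1$ with $\varphi=0$ at $t=-1/\eps$. Its elements vanish near $t=0$. Define
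$$
\J v=(q,\ Dq,\ \kappa D\phi,\ \kappa\phi_\varrho,\ \hat\se\kappa\phi)\in\xR^2\times\fh^3,\qquad\hat\se=\se(1+\eps\sT),\qquad d\mu=h^{-1}dm\,dt,
$$
and the following functionals on $\mathcal D$:
$$
\langle\J^*g,v'\rangle=\iint g\cdot\J v'\,d\mu,\qquad\langle\T v,v'\rangle=\iint(\varphi\,\partial_tq'-q\,\partial_t\varphi')\,dm\,dt .
$$
If $v$ is regular and $\varphi(-1/\eps)=0$, then $\langle\T v,v'\rangle=\iint(\varphi'\partial_tq-q'\partial_t\varphi)\,dm\,dt$. In particular $\T$ is symmetric on $\mathcal D$. Conversely, an identity $\T v=\J^*g$, with $g$ locally square integrable in time, includes the condition $\varphi(-1/\eps)=0$. Scalar differential operators in $m$ act on functionals by transposition with respect to $dm\,dt$.

\begin{lemma}\label{Form}
For regular $w$ with $\varphi(-1/\eps)=0$,
\begin{equation}\label{Feq}
\F(w)=Lw-\J^*\n(\J w)+\J^*g_a,\qquad L=\T-\J^*\B\J,
\end{equation}
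where the coefficients have the following properties.
\begin{itemize}
\item $\B=\B_0+O(\se\sd)$ with $\B_0=\operatorname{diag}(-1,1,1,1,0)$, and constants independent of $K$.
\item $\n(p)=\n(t,m;p)$ vanishes to second order at $p=0$. Near $p=0$, its derivatives with respect to $D$ and $p$ are uniformly bounded.
\item $\B$ and $\n'=\partial_p\n$ are symmetric, with zero fifth row and column.
\item $g_a=O(\se^{2K})$.
\end{itemize}
\end{lemma}

\begin{proof}
The bound for $g_a$ follows from the right-hand side of \eqref{Luke}, Proposition \ref{Approx} and $h/\sT\le\hat\se\kappa$. With $U=h^{1/2}u=O(\sd)$, the same proposition gives
$$
P^a:=P(R_a^2/2,\Phi_a)=(\tfrac12,0,U,0)+O(\se\sd).
$$
The only errors here without a further factor $\se$ are $\eps h_x$ in $P^a_2$ and $-\frac12\chi\eps h^{3/2}\varrho u_x$ in $P^a_4$. These do not depend on $K$.

We have $P(h^2q,\phi)=\mathbf S\J w$, where $\mathbf Sp=(p_1,\,p_2+2(D\log h)p_1,\,p_3,\,p_4)$. The nonlinear part of $\F$ is therefore given by
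$$
\n(p)=\mathbf S^*\big(\nabla E(P^a+\mathbf Sp)-\nabla E(P^a)-\nabla^2E(P^a)\mathbf Sp\big).
$$
Expanding $E$ at $(\frac12,0,U,0)$, its Hessian form equals
$$
\B_0\J w\cdot\J v'+U\kappa\big(qD\bar\phi'+q'D\bar\phi-\phi'^\circ Dq-\phi^\circ Dq'\big)
$$
up to a symmetric form with coefficients $O(\se\sd)$. Since $\partial_t^E(h^2q)=h^2\partial_tq-\partial_x(uh^2q)$, the time derivatives in \eqref{Luke} contribute
$$
\langle\T w,v'\rangle+\iint U\kappa(qD\varphi'+q'D\varphi)\,d\mu .
$$
After subtraction, the terms containing $U$ leave $\iint U\kappa D(q\phi'^\circ+q'\phi^\circ)\,d\mu$. Integration by parts turns this into a symmetric form in the first and fourth components, with coefficients $O(\se\sd)$.
\end{proof}

\subsection{Function Spaces}
At a fixed time, let $y=\int_0^m(\eps h^3)^{-1}dm'$, so that $D=\partial_y$. Call $\sw>0$ \emph{admissible} if $\sM\partial_m\log\sw=O(1)$. All $y$-derivatives of $\log\sw$ are then $O(\eps)$. For $j\in\mathbb Z$, define spaces $H^j_\sw$, $X^j_\sw$, $Y^j_\sw$ by the norms
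$$
\|g\|_{j,\sw}^2=\int_I\|\eps^{1/2}h\sw g\|^2_{H^j(dy)}dt,\qquad\|v\|_{X^j_\sw}=\|\J v\|_{j,\sw},\qquad\|F\|_{Y^j_\sw}=\inf_{F=\J^*g}\|g\|_{j,\sw}.
$$
Thus $\|g\|_{0,\sw}=\|\sw g\|_{L^2(\mu)}$, and $H^{-j}_{1/\sw}$ is dual to $H^j_\sw$ with respect to $\mu$.

Fix a multiple $s$ of $4$. Let $m_*=\eps^{-n_*}$, where the absolute constant $n_*\ge5$ is chosen in Section \ref{Sec4}. Let $\omega=\omega_0(m/m_*)$, where $\omega_0\ge1$ is smooth, equals $1$ on $[-1,1]$, and equals $|\cdot|^{1/3}$ near infinity. We measure regularity and spatial decay together by
$$
\Lambda=D^s+\omega^s .
$$

\begin{lemma}\label{Freeze}
Let $j\in\mathbb Z$, let $\sw$ be admissible, and let $\eps$ be small. The following hold with $C$ independent of $\sw$.
\begin{enumerate}[label=(\alph*)]
\item $\Lambda$ has a two-sided inverse, independent of $j$ and $\sw$, with $\|\Lambda^{-1}g\|_{j+l,\,\omega^{s-l}\sw}\le C\|g\|_{j,\sw}$ for $0\le l\le s$. The same bounds hold in the spaces $X$.
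\item At each time, given $g$ with $\sw g\in H^j(dy)$, there is a unique $\phi$ with $\varphi=0$ and $\sw\J(0,\phi)\in H^j(dy)$ such that
$$
\int\big(\B_0\J(0,\phi)-g\big)\cdot\J(0,\phi')\,h^{-1}dm=0\quad\text{for all test functions with }\varphi'=0.
$$
It satisfies $\|\sw\J(0,\phi)\|_{H^j}\le C\|\sw g\|_{H^j}$.
\end{enumerate}
\end{lemma}

The proof, by freezing coefficients, is in Appendix \ref{App}.

\begin{lemma}\label{Comm}
Write $[\Lambda,L]\Lambda^{-1}=K_1+K_2$, where $K_1=[D^s,L]\Lambda^{-1}$ and $K_2=[\omega^s,L]\Lambda^{-1}$. For admissible $\sw$,
$$
\|K_1z\|_{Y^0_\sw}\le C\|z\|_{X^{-1}_{\se\sd\sw}},\qquad K_2=\J^*\mathbf C\,\omega^s\J\Lambda^{-1},
$$
where $\mathbf C=O(\eps^{-2}\se)$ is supported in $|m|\ge m_*$.
\end{lemma}

\begin{proof}
The transpose of $D$ is $-D-D\log h^3$, and $D\log h=O(\se\sd)$. Direct differentiation gives
\begin{equation}\label{Rules}
\J D=(D+\mathbf C_1)\J,\qquad D\J^*=\J^*(D+\mathbf C_2).
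\end{equation}
The entries of $\mathbf C_1,\mathbf C_2$ are $O(\se\sd)$, except for the $(5,5)$ entries, which are $O(\se)$. Since $\B$ annihilates the latter, $[D,\J^*\B\J]=\J^*O(\se\sd)\J$.

Next, $[D,\partial_t]=-(\partial_t\log h^3)D$ and $\partial_t\log h=O(\sd/\sT)$. Hence
$$
\langle[D,\T]v,v'\rangle=\iint O(\se\sd)\,\kappa(\varphi'Dq-q'D\varphi)\,d\mu .
$$
Split $\varphi=\bar\phi+\phi^\circ$, and likewise $\varphi'$, and integrate by parts in the terms $\bar\phi'Dq$ and $q'D\phi^\circ$. This shows $[D,\T]=\J^*O(\se\sd)\J$. By \eqref{Rules}, all iterated commutators $\operatorname{ad}_D^l(L)$ with $l\ge1$ have this form. The bound for $K_1$ now follows from Lemma \ref{Freeze}(a) and
$$
[D^s,L]=\sum_{l=1}^s\binom sl\operatorname{ad}_D^l(L)D^{s-l}.
$$

Finally, $\omega$ commutes with $\T$, and $\J(\omega^sv)=\omega^s(1+O(\se/\hat\se))\J v$. The error is supported in $|m|\ge m_*$, where $\hat\se\simeq\eps^2$.
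\end{proof}

\section{Solvability of the Linearized System}\label{Sec4}

Define
$$
\varpi(t)=N^{-2}\sM(t,0),\quad\ell=\sqrt{m^2+\varpi^2},\quad a=m\Big(\frac\ell{1+\ell}\Big)^N,\quad b=\sqrt{\partial_ma},\quad\lambda=\se(1+N\sd).
$$
Let $\mathcal W$ be the Hilbert space of functions $w=\Lambda^{-1}z$ with finite norm
$$
\|w\|_{\mathcal W}^2=\|z\|^2_{X^{-1}_{\lambda/b}}+\|\T z\|^2_{Y^{-1}_{\lambda/b}} .
$$

\begin{theorem}\label{Linear}
Let $N$ be large depending on $s$, and let $\eps$ be small. Let $\B'(t,m)$ be measurable and symmetric, with zero fifth row and column, and with $|\B'|+|D\B'|\le\se\sd$. Then for every $F\in Y^0_{1/b}$ there is $w\in\mathcal W$ such that
$$
\Lambda Lw-\J^*\B'\J\Lambda w=F,\qquad\|w\|_{\mathcal W}\le C\|F\|_{Y^0_{1/b}} .
$$
\end{theorem}

The proof takes up this section. Put $\tilde\B=\B+\B'$ and $\tilde L=\T-\J^*\tilde\B\J$, and note that
\begin{equation}\label{Btilde}
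|\tilde\B-\B_0|\le C\se\sd,\qquad|\partial_m\tilde\B|\le C\sd/\sM .
\end{equation}
In terms of $z=\Lambda w$, the equation is $(\tilde L+K_1+K_2)z=F$.

\medskip\noindent\textbf{Step 1: The Weight.}
We have
$$
b^2=\Big(\frac\ell{1+\ell}\Big)^N\Big(1+\frac{N}{1+\ell}\,\frac{m^2}{\ell^2}\Big),\qquad\ell\simeq_N\sM,\qquad|\varpi'|\le CN^{-2}h^{3/2}.
$$
So $b$ is admissible, $b\simeq_N\min(1,\sM)^{N/2}$, and $|\partial_t\log b|\le C_N/\sT$. Moreover,
\begin{equation}\label{Weight}
|a|\le\frac{C\sM}{1+N\sd}\,b^2,\qquad|\partial_ta|\le\frac CNh^{3/2}b^2 .
\end{equation}
Indeed, $|a|/b^2\le|m|\le C\sM$ everywhere. If $|m|\le\varpi$, this ratio is at most $CN^{-2}\sM$. If $|m|\ge\varpi$, it is at most $2|m|(1+\ell)/N\le C\sM/(N\sd)$. The second inequality follows from $|\partial_ta|\le N|\varpi'|b^2$.

\medskip\noindent\textbf{Step 2: The Multiplier Estimate.}
For $v\in\mathcal D$ put
$$
Mv=\big(a\,\partial_mq,\ \partial_m(a\phi)\big)\in\mathcal D,\qquad p=\J v,\qquad p^\flat=(p_1,p_2,p_3,p_4).
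$$
By the Leibniz rule, $\partial_m\log h=O(\sd/\sM)$ and \eqref{Weight},
\begin{equation}\label{JM}
\J Mv=a\,\partial_mp+b^2\operatorname{diag}(0,1,2,1,0)p+\mathbf r,\qquad|\mathbf r|\le\frac CNb^2|p^\flat|+C_Nb^2|p_5| .
\end{equation}
Pair this with $\tilde\B p$, and integrate the first term by parts using the symmetry of $\tilde\B$. By \eqref{Btilde} and \eqref{Weight},
$$
\iint\tilde\B p\cdot\J Mv\,d\mu=\frac12\iint b^2\big(|p_1|^2+|p_2|^2+3|p_3|^2+|p_4|^2\big)d\mu
$$
up to an error bounded by
\begin{equation}\label{Err}
\iint b^2\Big(\frac CN|p^\flat|^2+C_N|p^\flat||p_5|\Big)d\mu .
$$
The time derivative produces no boundary terms, since $\varphi$ vanishes at both ends of $I$:
$$
\langle\T v,Mv\rangle=-\iint a\,\partial_t(\varphi q_m)\,dm\,dt
=\iint\Big(h^{-3/2}a_t\,\kappa\big(\phi^\circ Dq-qD\bar\phi\big)-ha_{tm}\bar\phi q\Big)d\mu .
$$
This is also bounded by \eqref{Err}, by \eqref{Weight} and $h|a_{tm}|\le C_Nb^2\hat\se\kappa$.

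Now $a\,\partial_m=a(\se\sM)^{-1}D$, and $\lambda|a|/(\se\sM)\le Cb^2$ by \eqref{Weight}. Since $\lambda\le C_N\eps$ and $y$-derivatives of the coefficients gain a factor $C_N\eps$, \eqref{JM} gives $\|Mv\|_{X^{-1}_{\lambda/b}}\le C\|v\|_{X^0_b}$. For large $N$ we conclude that
\begin{equation}\label{Mor}
\|v\|_{X^0_b}\le C\|\tilde Lv\|_{Y^1_{b/\lambda}}+C_N\|p_5\|_{0,b}.
\end{equation}

\medskip\noindent\textbf{Step 3: The Longest Waves.}
We remove the last term of \eqref{Mor} by unique continuation. For $\theta=2^{-j}/\eps$, $j\ge0$, let $h_\theta=\min(1,\theta^\alpha)$ and $m_\theta=h_\theta^{3/2}\theta$. Define the cells
$$
\{-\theta<t<0,\ |m|<m_\theta\}\setminus\{t\ge-\theta/2,\ |m|\le m_\theta/16\}.
$$
For $\theta=1/\eps$, we also count as cells the squares $(-\theta,0)\times(l\theta,(l+1)\theta)$ with $l\in\mathbb Z\setminus\{-1,0\}$. The cells cover $I\times\xR$ up to a null set, with bounded overlap. Each is connected and has an edge on $t=0$. On each, $h\simeq h_\theta$, $\hat\se\kappa\simeq h_\theta/\theta$, and $b$ is comparable to a constant, with bounds depending on $N$.

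We claim that for every $\delta>0$ there is $C_\delta$ such that, if $\eps$ is small, $v\in\mathcal D$ and $\tilde Lv=\J^*g$, then on every cell $\mathcal C$
\begin{equation}\label{Cell}
\|p_5\|_{L^2(\mathcal C,\mu)}\le\delta\|p^\flat\|_{L^2(\mathcal C,\mu)}+C_\delta\|g\|_{L^2(\mathcal C,\mu)} .
\end{equation}
Divide $t,m,h,\phi$ by $\theta,m_\theta,h_\theta,\theta/h_\theta$ respectively, and translate the squares. This preserves the form of $p^\flat$ and of the equation, with $\eps$ replaced by $\eps h_\theta^{3/2}/\theta\le\eps$. There are now only two cells, $|p_5|\simeq\|\phi\|_\fh$, and $h^{\pm1}$ are bounded in $C^2$.

If the claim fails, there is a sequence on one fixed cell with
$$
\eps\to0,\qquad\|\phi\|_{L^2}=1,\qquad\|p^\flat\|_{L^2}\le C/\delta,\qquad\|g\|_{L^2}\to0 .
$$
Along it, $\phi_\varrho\to0$ in $L^2$, so $\phi-\bar\phi$ and $\varphi-\bar\phi$ tend to zero. The cell is a finite union of rectangles. On each of them $\bar\phi$ is bounded in $L^2_tH^1_m$, and testing the equation with $(q',0)$ bounds $\partial_t\varphi$ in $L^2_tH^{-1}_m$. By the Aubin-Lions lemma $\varphi$, hence $\bar\phi$, is precompact in $L^2_tH^{-1}_m$. By interpolation $\bar\phi$ is precompact in $L^2$.

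Along a subsequence, $\phi\to\phi_\infty(t,m)\not\equiv0$ strongly, $q\rightharpoonup q_\infty$, and $h$ converges in $C^1$. Also $\tilde\B\to\B_0$ uniformly. Test the equation with functions independent of $\varrho$. They need not vanish on the edges lying in $t=0$, because $v$ does. In the limit,
$$
\partial_t\phi_\infty=q_\infty/h,\qquad\partial_tq_\infty+\tfrac12\partial_m(h^4\partial_m\phi_\infty)=0 .
$$
These equations hold across $t=0$ when $(q_\infty,\phi_\infty)$ is extended by zero and $h$ by reflection. So $\phi_\infty\in H^1$ solves $\partial_t(h\partial_t\phi_\infty)+\frac12\partial_m(h^4\partial_m\phi_\infty)=0$ in the doubled cell, and vanishes for $t>0$. A solution of a real second order elliptic equation with Lipschitz coefficients on a connected open set is zero if it vanishes on an open subset \cite[Section 17.2]{Hor}. This contradiction proves \eqref{Cell}.

Sum the squares of \eqref{Cell} with the weight $b^2$, and choose $\delta$ small depending on $N$. Since $\|g\|_{0,b}\le C_N\eps\|g\|_{1,b/\lambda}$, \eqref{Mor} becomes
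\begin{equation}\label{Apriori}
\|v\|_{X^0_b}\le C\|\tilde Lv\|_{Y^1_{b/\lambda}},\qquad v\in\mathcal D .
\end{equation}
It is essential for Step 6 that this constant is independent of $N$.

\medskip\noindent\textbf{Step 4: Duality.}
Let $F\in Y^0_{1/b}$. By \eqref{Apriori}, the map $\tilde Lv\mapsto\langle F,v\rangle$ extends to a bounded functional on $Y^1_{b/\lambda}$. The dual of this quotient space is the closure of $\J\mathcal D$ in $H^{-1}_{\lambda/b}$. Since $\tilde L$ is symmetric on $\mathcal D$, we obtain $z$ with
\begin{equation}\label{Base}
\tilde Lz=F,\qquad\|z\|_{X^{-1}_{\lambda/b}}\le C\|F\|_{Y^0_{1/b}} .
\end{equation}

\medskip\noindent\textbf{Step 5: The Far Field.}
The operator $K_2$ is not small, and we compensate for it using the equation on the cylinder. We claim that there is an absolute constant $C_1$, independent of $n_*$, with the following property. If $g$ is supported in $|m|\ge m_*$, there is $z'$ with
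\begin{equation}\label{Far}
\|z'\|_{X^0_{\lambda/b}}+\|\tilde Lz'-\J^*g\|_{Y^0_{1/b}}\le C\eps^{-C_1}\big\||m|^{-1}g\big\|_{2,1}.
\end{equation}
For $|m|\ge m_*/8$ we have $h-1=O(|m|^{-1})$, $b\simeq1$, $\lambda\simeq\se\simeq\eps/|m|$ and $\hat\se\simeq\eps^2$. There $\J v$ is equivalent to $(q,q_m,\phi_m,\phi_\varrho,\phi)$ up to fixed powers of $\eps$.

Let $L_\infty$ be the operator $L$ with $h=1$ and $\B=\B_0$. We first solve $L_\infty v=\J^*g$ for $g\in L^2_tH^2_y$. Divide $t$ and $\phi$ by $\eps$, so that the time interval has length $T_*=\eps^{-2}$, and take the Fourier transform in $y=m/\eps$. At frequency $\zeta$ write
$$
\phi=\varphi\,I_0(\zeta\varrho)/I_0(\zeta)+\phi_0 .
$$
The function $\phi_0$ has zero trace and solves a coercive problem, so $\langle\zeta\rangle\|\phi_0\|_\fh+\|\partial_\varrho\phi_0\|_\fh\lesssim|\tilde g|$. Here $\tilde g$ is the transformed source, which satisfies $\|\langle\zeta\rangle^2\tilde g\|_{L^2}\lesssim\eps^{-C}\|g\|_{2,1}$. With $G_0=\zeta I_1(\zeta)/I_0(\zeta)$, the remaining equations are
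$$
\dot q=G_0\varphi+f_1,\qquad\dot\varphi=(1-\zeta^2)q+f_2,\qquad|f_1|\lesssim\langle\zeta\rangle^{1/2}|\tilde g|,\quad|f_2|\lesssim\langle\zeta\rangle|\tilde g|,
$$
with $\varphi=0$ at the initial time.

For $|\zeta|\ge2$, solve with zero initial data and use the energy $(\zeta^2-1)|q|^2+G_0|\varphi|^2$. For $|\zeta|\le2$, extend $f_1$ oddly and $f_2$ evenly across the initial time, and triangularize the bounded $2\times2$ matrix unitarily. Integrate each scalar equation from the end of the interval from which it does not grow. Then take the even part of $q$ and the odd part of $\varphi$. In both cases
$$
\big\|\langle\zeta\rangle|q|+\langle\zeta\rangle^{1/2}|\varphi|\big\|_{L^2_t}\lesssim T_*^2\langle\zeta\rangle^{3/2}\|\tilde g\|_{L^2_t}.
$$
So $(q,q_m,\phi_m,\phi_\varrho,\phi)$ is bounded in $L^2$ by $\eps^{-C}\|g\|_{2,1}$, with an absolute exponent.

Now decompose $g=\sum g_l$ dyadically, with $|m|\simeq2^l$ on the support of $g_l$. Solve $L_\infty v_l=\J^*g_l$ and put $z'=\sum\chi_l(m)v_l$, where $\chi_l$ is a dyadic cut-off equal to $1$ on the support of $g_l$. On the support of $\chi_l$ we have $\lambda/b\lesssim2^{-l}$. There the forms $\tilde L-L_\infty$ and $[L_\infty,\chi_l]$ contain no time derivatives, and their coefficients are bounded by $\eps^{-C}2^{-l}$. Summing squares proves \eqref{Far}. We now fix $n_*=C_1+5$.

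\medskip\noindent\textbf{Step 6: Conclusion.}
Let $\|F\|_{Y^0_{1/b}}=1$ and take $z$ from \eqref{Base}. By Lemma \ref{Comm}, $K_2z=\J^*g$ with $g$ supported in $|m|\ge m_*$, where $|m|\simeq m_*\omega^3$. Lemma \ref{Freeze}(a) with $j=-1$, $l=3$ gives
$$
\big\||m|^{-1}g\big\|_{2,1}\le C\eps^{-2}m_*^{-1}\|\Lambda^{-1}z\|_{X^2_{\omega^{s-3}\lambda/b}}\le C\eps^{C_1+3}.
$$
Take $z'$ from \eqref{Far}, whose left-hand side is then at most $C\eps^3$. We have
$$
(\tilde L+K_1+K_2)(z-z')-F=K_1(z-z')-K_2z'-(\tilde Lz'-K_2z).
$$
By Lemma \ref{Comm} and $\se\sd\le\lambda/N$, the three terms on the right have $Y^0_{1/b}$ norms at most $C/N$, $C\eps$ and $C\eps^3$. Their sum is at most $1/2$ for large $N$ and small $\eps$. Iterating gives an exact solution $z$, bounded in $X^{-1}_{\lambda/b}$. The equation $\T z=\J^*\tilde\B\J z-K_1z-K_2z+F$ then bounds $\T z$ in $Y^{-1}_{\lambda/b}$. This proves Theorem \ref{Linear}.\qed

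\section{The Nonlinear Problem}\label{Sec5}

We now prove Theorem \ref{Main}. Fix $B\ge2k+2$, large depending on $\alpha$. In this section, constants may depend on every parameter except $\eps$.

\subsection{Bounds on a Small Ball}
Let $\mathcal K=\{w:\|w\|_{\mathcal W}\le\eps^{n_0}\}$ and
$$
\|p\|_\sharp=\|p\|_{s-1,\lambda/b}+\|p\|_{0,\omega^{s-1}\lambda/b}.
$$
By Lemma \ref{Freeze}(a), $\|\J w\|_\sharp\lesssim\eps^{n_0}$ on $\mathcal K$.

\begin{lemma}\label{Trace}
If $s,N,n_0$ are large, then every $w=(q,\phi)\in\mathcal K$ satisfies $\varphi(-1/\eps)=0$ and
\begin{equation}\label{TraceB}
\sup_{t\in I}\big\|\se^{-B}(q,\varphi)(t)\big\|_{H^{s/2+2}(dy)}+\big\|\partial_t(q,\varphi)\big\|_{s/2+2,\,\se^{-B}}\le1 .
\end{equation}
\end{lemma}

\begin{proof}
In this proof, $C'$ denotes exponents that depend only on $\alpha$ and come from \eqref{Poly}. Test $\T\Lambda w$ with functions independent of $\varrho$. This shows that $\Lambda(q,\varphi)$ and its time derivative are bounded by $C\eps^{n_0}$ in $H^{-2}_{\se^{C'}/b}$, and that $\Lambda\varphi$ vanishes initially. We have
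$$
\partial_t(q,\varphi)=\Lambda^{-1}\big(\partial_t\Lambda-[\partial_t,\Lambda]\big)(q,\varphi),\qquad[\partial_t,\Lambda]=\sum_{j\le s}O(\sT^{-1})D^j .
$$
By Lemma \ref{Freeze}(a), $(q,\varphi)$ and $\partial_t(q,\varphi)$ are bounded by $C\eps^{n_0}$ in $H^{s/2+2}_\sw$, where $\sw=\omega^{s/2-4}\se^{C'}/b$.

For $\sT\le1$ we have $1/b\simeq\sT^{-\gamma N/2}$, and for $\sT\ge1$ we have $\omega^3\gtrsim\sT/m_*$. So for any $B'$,
$$
\omega^{s/2-4}/b\gtrsim(\eps/m_*)^{B'}\se^{-B'}\qquad\text{if }N\ge2B'\text{ and }s/2-4\ge3B' .
$$
Apply the inequality $\sup_t\|V\|_{L^2(dm)}\lesssim\|V\|_{L^2(dm\,dt)}+\|\partial_tV\|_{L^2(dm\,dt)}$ to
$$
V=\se^{-B}(\eps h^3)^{-1/2}D^j(q,\varphi),\qquad j\le s/2+2 .
$$
Differentiating the coefficients costs $\sT^{-1}\lesssim\se^{-C'}$. It suffices to take $B'=B+C'$ with $C'$ large, and $n_0>(n_*+1)B'$.
\end{proof}

Fix such $s\ge2k$, $N$ and $n_0$, with $N$ also large enough for Theorem \ref{Linear}. By \eqref{Poly} we can then fix $K\ge2k+2$ so that, for small $\eps$,
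\begin{equation}\label{Source}
\|g_a\|_{s,\,\omega^s/b}\le\eps^{n_0+1},\qquad\sup_t\|\se^{-B}g_a(t)\|_{H^s(dy)}\le1 .
\end{equation}

Lemma \ref{Trace} controls only boundary values uniformly in time. We therefore replace the potential by the harmonic one with the same trace.

\begin{lemma}\label{Harm}
For $w=(q,\phi)\in\mathcal K$ there is a unique $\hat w=(q,\hat\phi)$, with trace $\varphi$ and finite energy at each time, such that $\langle\F(\hat w),(0,\phi')\rangle=0$ whenever $\varphi'=0$. The function $\hat p=\J\hat w$ satisfies
\begin{equation}\label{HarmB}
\sum_{j\le s/2}|D^j\hat p|\lesssim\se^3,\qquad\|\hat p\|_\sharp\lesssim\eps^{n_0}.
\end{equation}
If $w_n\rightharpoonup w$ in $\mathcal K$, then $D^j\hat p_n\to D^j\hat p$ pointwise for $j\le s/2$.
\end{lemma}

\begin{proof}
The term $\T\hat w$ vanishes on these test functions, and $E$ is quadratic in $(P_3,P_4)$. So the problem is linear in $\hat\phi$ and is posed at each time separately. The third and fourth components of $\B p+\n(p)$ have the form $(1+\mathbf A)(p_3,p_4)+\mathbf a$. Here $\mathbf A,\mathbf a$ are smooth functions of $(y,q,Dq)$, with $\mathbf A=O(\se)$ and $\mathbf a=0$ when $q=Dq=0$. By \eqref{TraceB}, multiplication by $\mathbf A$ has norm $\lesssim\eps$ on $H^{s/2+1}(dy)$.

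Apply Lemma \ref{Freeze}(b) to $\hat\phi-\varphi$ and solve by iteration. Since $B$ is large, this gives a unique solution with
$$
\sup_t\|\se^{-3}\hat p(t)\|_{H^{s/2+1}}\lesssim1,
$$
and the first bound follows by Sobolev embedding.

For the second bound, apply Lemma \ref{Freeze}(b) to $\hat\phi-\phi$ in the two norms that make up $\|\cdot\|_\sharp$. In a product with at most $s$ derivatives in total, at most one factor carries more than $s/2$ of them. The first bound therefore gives
$$
\|\hat p\|_\sharp\lesssim\|\J w\|_\sharp+\|g_a\|_\sharp+\eps\|\hat p\|_\sharp .
$$
The same inequality between successive iterates shows that $\|\hat p\|_\sharp$ is finite, so the last term can be absorbed.

Finally, let $w_n\rightharpoonup w$ and fix $t$. Since $\se\to0$ as $|m|\to\infty$, \eqref{TraceB} and Rellich's theorem give $(q_n,\varphi_n)(t)\to(q,\varphi)(t)$ in $H^2$. The energy estimate gives $\hat p_n(t)\to\hat p(t)$ in $L^2$. Interpolation with the $H^{s/2+1}$ bound gives convergence in $C^{s/2}$.
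\end{proof}

\subsection{The Fixed Point}
For $w\in\mathcal K$ define
$$
\mathcal Q(\hat w)=\Lambda\J^*\n(\hat p)-\J^*\n'(\hat p)\J\Lambda\hat w .
$$
Expand this using \eqref{Rules} and the chain rule. The terms containing $D^s\hat p$ cancel, and every remaining term is at least quadratic in $\hat p$. By \eqref{HarmB}, $\mathcal Q(\hat w)=\J^*g$ with
$$
|g|\lesssim\se^3\Big(\sum_{j<s}|D^j\hat p|+\omega^s|\hat p|\Big).
$$
Since $\se^3\omega\lesssim\eps\lambda$, this and \eqref{Source} give
\begin{equation}\label{Small}
\|\mathcal Q(\hat w)-\Lambda\J^*g_a\|_{Y^0_{1/b}}\lesssim\eps^{n_0+1}.
\end{equation}
Let $\Gamma(w)$ be the set of all $\tilde w\in\mathcal K$ such that
\begin{equation}\label{Iter}
\Lambda L\tilde w-\J^*\n'(\hat p)\J\Lambda\tilde w=\mathcal Q(\hat w)-\Lambda\J^*g_a .
\end{equation}
This set is convex. By \eqref{HarmB} and \eqref{Poly}, $\B'=\n'(\hat p)$ satisfies the hypotheses of Theorem \ref{Linear}. Hence \eqref{Small} shows that $\Gamma(w)$ is nonempty for small $\eps$.

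In the weak topology $\mathcal K$ is compact and metrizable, and the graph of $\Gamma$ is closed. Indeed, let $w_n\rightharpoonup w$ and $\Gamma(w_n)\ni\tilde w_n\rightharpoonup\tilde w$, and test \eqref{Iter} with a fixed element of $\mathcal D$. By Lemma \ref{Harm}, each term of $\mathcal Q(\hat w_n)$ is a bounded, pointwise convergent coefficient applied to one factor converging weakly in $L^2_{\rm loc}$. Likewise $\n'(\hat p_n)$ and its first $y$-derivative converge boundedly, while $\J\Lambda\tilde w_n$ converges weakly in $H^{-1}_{\lambda/b}$. So \eqref{Iter} passes to the limit.

The Kakutani-Fan theorem \cite{Fan} states that a set-valued map of a nonempty compact convex subset of a Hausdorff locally convex space into itself has a fixed point, if it has closed graph and nonempty convex values. We obtain $w\in\Gamma(w)$.

We claim that $\hat w=w$. Put $z_0=\Lambda(\hat w-w)$. Its first component and its trace vanish, and $z_0\in X^{-1}_\sw$ for $\sw=\lambda/(b\omega)$. By \eqref{Feq} and \eqref{Iter},
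\begin{equation}\label{Last}
\Lambda\F(\hat w)=(\tilde L+K_1+K_2)z_0 .
\end{equation}
The transpose of $\Lambda$ preserves the class of test functions $(0,\phi')$ with $\varphi'=0$. On this class, both $\Lambda\F(\hat w)$ and $\T z_0$ vanish. By \eqref{Btilde} and Lemma \ref{Comm}, the operators $\J^*(\tilde\B-\B_0)\J$, $K_1$ and $K_2$ have norm $\lesssim\eps$ from $X^{-1}_\sw$ to $Y^{-1}_\sw$. Lemma \ref{Freeze}(b) gives $\|z_0\|_{X^{-1}_\sw}\lesssim\eps\|z_0\|_{X^{-1}_\sw}$, so $z_0=0$ and $\hat w=w$.

Now $\F(w)$ depends only on $(q',\varphi')$. By Lemma \ref{Trace} and \eqref{HarmB}, it is represented by two functions in a weighted $L^2$ space. They are annihilated by $\Lambda$, by \eqref{Last}. Lemma \ref{Freeze}(a) gives $\F(w)=0$.

\subsection{Proof of the Main Theorem}
Set $R^2=R_a^2+2h^2q$ and $\Phi=\Phi_a+\phi$. Proposition \ref{Approx} and \eqref{TraceB} give
\begin{equation}\label{Close}
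|R/h-1|\lesssim\se^2,\qquad\eps|R_x|\lesssim\se,\qquad\big|\partial_x\Phi|_{\varrho=1}-u\big|\lesssim h^{-1/2}\se^2 .
\end{equation}
They also show that $R-1$ and $\Phi|_{\varrho=1}$ are continuous on $I$ with values in $H^k(dx)$. By Lemma \ref{Harm}, $\Psi$ is the variational harmonic extension of its trace, and it is $C^1$ up to the boundary by elliptic regularity. Then \eqref{Luke} gives $\R_1=\R_2=0$. Undoing the scaling, we have a solution of \eqref{EQ} on $[0,T_*)$.

At the initial time, $\Phi_a=0$ and $\varphi=0$, so $\psi(0)=0$. At that time $\sd,\se\lesssim\eps$, and $D$ is $h$ times the physical axial derivative. Hence
$$
\|\eta(0)\|_{H^k}\le C(\eps^{K-1}+\eps^B)\le\eps^{2k}=T_*^{-k}.
$$
By reversibility, the formula $(\eta,\psi)(-t)=(\eta,-\psi)(t)$ extends the solution to $(-T_*,T_*)$.

The estimates \eqref{Shape} follow from \eqref{hx} and \eqref{Close}. By \eqref{TraceB}, $q$ converges locally uniformly in $m\ne0$ at the singular time. Together with \eqref{Shape}, this gives the limiting surface, which has two cusps because $\alpha/\beta>1$. Finally, $\sup_m\se\to0$ at the singular time. So \ref{S3}, \ref{S4} and \eqref{Close} give the velocity asymptotics and the self-similar limit, with $\mathsf H$ defined by
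$$
\mathsf H\Big(\int_0^m h_*(m')^{-2}dm'\Big)=h_*(m).
$$
The integral is a diffeomorphism of $\xR$, since $h_*\simeq\langle m\rangle^{\alpha/\gamma}$ and $2\alpha<\gamma$. Theorem \ref{Main} is proved.\qed

\appendix
\section{Two Elliptic Lemmas}\label{App}

\begin{lemma}\label{Strip}
Let $\mathcal P$ be the Laplacian on $\Sigma$ plus lower order terms with coefficients in $C^\infty_b(\Sigma)$. Then $\mathcal P:S(\sw)\to S(\sw)$ is surjective for every weight $\sw$.
\end{lemma}

\begin{proof}
Conjugating by $\sw$, we may assume $\sw=1$. Extend the coefficients and the right-hand side $g$ as $C_b^\infty$ functions to $\Sigma'=\{|\vartheta|<2\}$. We use the classical Carleman estimate with convex weight $e^\vartheta$ (cf. \cite[Section 17.2]{Hor}): for large $\varsigma$ and $v\in C_c^\infty(\Sigma')$,
$$
\varsigma^3\|e^{\varsigma e^\vartheta}v\|_{L^2}^2+\varsigma\|e^{\varsigma e^\vartheta}\nabla v\|^2_{L^2}\le C\|e^{\varsigma e^\vartheta}\Delta v\|_{L^2}^2 .
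$$
The operators $\mathcal P_j=\cosh(\sigma-j)\,\mathcal P\cosh(\sigma-j)^{-1}$, $j\in\mathbb Z$, have uniformly bounded coefficients. Fixing $\varsigma$ large gives $\|v\|_{L^2}\le C\|\mathcal P_j^*v\|_{L^2}$ uniformly in $j$.

Write $g=\sum g_j$, where $g_j$ is the restriction of $g$ to $j\le\sigma<j+1$. By duality there are $v_j$ with $\mathcal Pv_j=g_j$ in $\Sigma'$ and $\|\cosh(\sigma-j)v_j\|_{L^2}\le C$. The sum $v=\sum v_j$ is uniformly locally square integrable and solves $\mathcal Pv=g$. Interior elliptic estimates give $v\in C_b^\infty(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Freeze}]
We work at a fixed time. If all coefficients and weights are constant, both statements follow from the Fourier transform in $y$. For (a) we use $\zeta^s+\omega^s\simeq\sum_{l\le s}\omega^{s-l}\langle\zeta\rangle^l$. For (b) we use the Poincar\'e inequality
$$
\zeta^2\|\phi\|_\fh^2+\|\phi_\varrho\|_\fh^2\gtrsim\langle\zeta\rangle^2\|\phi\|_\fh^2\qquad\text{when }\varphi=0 .
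$$

In general, take a partition $\sum\chi_i^2=1$ by translates of a function of $\eps^{1/2}y$. On the support of $\chi_i$, each coefficient and each weight is a constant times a function within $C_\sw\eps^{1/2}$ of $1$, in any fixed $C^l$ norm. Let $\mathcal G_i$ be the inverse with coefficients frozen there. Commutators with $\chi_i$ also gain a factor $\eps^{1/2}$. So $\sum\chi_i\mathcal G_i\chi_i$ is a left and a right inverse up to errors of norm $C_\sw\eps^{1/2}$, which a Neumann series removes. This construction does not depend on $j$ or $\sw$.

For the spaces $X$ in (a), apply the scalar result to $q$, $\phi$, $\phi_\varrho$ and $D\phi$ with the appropriate weights. For the last of these, use $\Lambda D\phi=D\Lambda\phi-(D\omega^s)\phi$ and $D\omega^s=O(\hat\se\,\omega^s)$.
\end{proof}

\end{document}
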